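\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Stable Hamiltonian stationary Lagrangians]{Stable Hamiltonian stationary Lagrangians of unbounded topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed Lagrangian surfaces of arbitrarily large topological complexity in $\C^2$ that locally minimize area under Hamiltonian deformations. All but finitely many of the closed surfaces with a Lagrangian embedding in $\C^2$ have such an embedding, and every orientable surface of large genus has such an immersion. As a consequence, every closed symplectic manifold of dimension at least four, with any compatible metric, contains infinitely many pairwise non-homeomorphic embedded stable Hamiltonian stationary Lagrangians. The surfaces consist of product tori joined by necks, whose ends are modelled on radial solutions that are not special Lagrangian.
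\end{abstract}
\maketitle

\section{Introduction}

Hamiltonian stationary submanifolds are the critical points of volume among the Lagrangian submanifolds in a fixed Hamiltonian isotopy class. Oh \cite{Oh} studied them in order to find representatives of least volume, so the stable ones are of particular interest. The problem resembles the isoperimetric problem, where stability is very restrictive: a closed stable constant mean curvature hypersurface of Euclidean space is a round sphere \cite{BdC}. In this paper we show that stable Lagrangians obey no such rigidity. They have infinitely many topological types in every dimension $n\ge2$, even when they are embedded.

Let $X:L\to\C^n$ be a Lagrangian immersion of a closed manifold. Its phase $\theta$ is defined locally by $X^*(dz_1\wedge\dots\wedge dz_n)=e^{i\theta}dV$. The form $d\theta$ is globally defined, the mean curvature vector is $i\nabla\theta$, and $X$ is Hamiltonian stationary if and only if
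\begin{equation}\label{HS}
\Delta\theta=0 .
\end{equation}
In that case the second variation of volume in the direction $i\nabla f$ is
\begin{equation}\label{Q}
Q(f)=\int_L (\Delta f)^2+\langle\nabla f,\nabla\theta\rangle^2-2A(\nabla f,\nabla f,\nabla\theta)\,dV,
\end{equation}
where $A_{klm}=\langle X_{kl},iX_m\rangle$ is the second fundamental form \cite[Theorem 3.4]{Oh}. The immersion is \emph{stable} if $Q\ge0$. Let $W_n$ be the space of real polynomials
\[
c+\operatorname{Re}\sum b_kz_k+\sum c_{kl}z_k\bar z_l,\qquad c\in\R,\quad c_{kl}=\bar c_{lk}.
\]
These generate the rigid motions $U(n)\ltimes\C^n$, so their restrictions to $L$ lie in the kernel of $Q$. We call $X$ \emph{strictly stable} if $Q(f)>0$ for every other $f$. In the language of Joyce, Lee and Schoen \cite{JLS}, this means stable and rigid. By G\aa rding's inequality and Taylor's formula, a strictly stable Lagrangian has smaller volume than all of its sufficiently small Hamiltonian deformations, apart from its rigid motions.

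Our main result is the following.

\begin{thm}\label{one}
There is an integer $k_0$ such that for every $k\ge k_0$:
\begin{enumerate}
\item the closed nonorientable surface of Euler characteristic $-4k$ has a strictly stable Hamiltonian stationary Lagrangian embedding in $\C^2$;
\item the closed orientable surface of genus $k$ has a strictly stable Hamiltonian stationary Lagrangian immersion in $\C^2$.
\end{enumerate}
\end{thm}

A closed connected surface has a Lagrangian embedding in $\C^2$ exactly when it is a torus, or is nonorientable with Euler characteristic a negative multiple of $4$ \cite{Gi,Au,Sh,Ne}. So with finitely many possible exceptions, stability places no restriction on the topology of an embedded Lagrangian surface. The same phenomenon occurs in all dimensions and in all closed ambient spaces.

\begin{thm}\label{two}
Let $n\ge2$. Then $\C^n$ contains infinitely many pairwise non-homeomorphic closed, connected, embedded, strictly stable Hamiltonian stationary Lagrangians. Every closed symplectic $2n$-manifold, with any compatible metric, contains infinitely many pairwise non-homeomorphic closed, connected, embedded, stable ones.
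\end{thm}

Theorem \ref{one} follows from Propositions \ref{config}, \ref{exist} and \ref{stable}. Theorem \ref{two} follows from Proposition \ref{product} and the main theorem of \cite{JLS}.

The closed stable examples in $\C^n$ that we have found in the literature are all homogeneous. They are Oh's products of circles \cite{Oh} and the symmetric $R$-spaces of Amarzaya and Ohnita \cite{AO}; see also \cite[Section 2.3]{JLS}. In $\C^2$ they are all product tori. Castro and Urbano \cite{CU} found unstable tori, and H\'elein and Romon \cite{HR1,HR2} described all Hamiltonian stationary tori. Lee and Lee \cite{LL} recently showed that the Clifford torus is the only closed stable example among Hamiltonian stationary self-shrinkers in $\C^2$. Direct minimization, as developed by Schoen and Wolfson \cite{SW}, produces surfaces that may have cone points, and Gaia, Li and Orriols \cite{GLO} showed that the stable cones are in fact minimizing.

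Our starting point is the work of Chen and Warren \cite{CW} on radial solutions of \eqref{HS}. They proved that in dimension two a radial graphical solution over an unbounded domain is special Lagrangian. The radial solutions excluded by their theorem have nonzero flux, and their tangent planes keep turning. The simplest ones are spirals, along which the phase is a multiple of $\log r$. Attaching two slowly turning spirals to a Lawlor neck \cite{La}, we can join two sheets whose phases are \emph{different}. For the right choice of neck, the flux makes the neck stable. It also exerts a force of a definite sign on each sheet. We arrange a finite family of product tori so that these one-sided forces hold every torus in place, and put a neck at their intersection points.

Several of the tools are borrowed. The linear first order form of \eqref{HS} is due to H\'elein and Romon \cite{HR1,HR2}. Lawlor necks were used to desingularize special Lagrangians by Butscher \cite{Bu1} and Joyce \cite{Jo}, and contact stationary Legendrians by Butscher \cite{Bu2}. Balancing conditions go back to Kapouleas \cite{Ka}. The link between one-sided rigidity and equilibria with forces of prescribed sign comes from the theory of tensegrity frameworks \cite{RW}.

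In section 2 we study the three local models: tori, spirals and necks. In section 3 we find the configurations of tori. In section 4 we solve the gluing problem, and in section 5 we prove stability and Theorem \ref{one}. Section 6 treats higher dimensions.

\section{The linear equation and its radial solutions}

We write $\langle\,,\rangle$ for the real inner product of $\C^2$, and $W=W_2$. Let
\[
K(z_1,z_2)=(-\bar z_2,\bar z_1),\qquad K_\theta=e^{i\theta}K .
\]
Each $K_\theta$ is an orthogonal complex structure that anticommutes with $i$ and commutes with $SU(2)$. Given a harmonic function $\theta$, defined modulo $2\pi$, and a conformal coordinate $x+iy$, set
\[
DX=X_x+K_\theta X_y .
\]
The equation $DX=0$ says that $X_y=K_\theta X_x$. The vectors $v$ and $K_\theta v$ are Hermitian orthogonal, and $\det(v,K_\theta v)=e^{i\theta}|v|^2$. So an immersion with $DX=0$ is conformal and Lagrangian with phase $\theta$, and therefore solves \eqref{HS}.

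A holomorphic change of coordinate multiplies $DX$ by a nonzero factor $a+bK_\theta$. Replacing $(y,\theta)$ by $(-y,\theta+\pi)$ leaves $DX$ unchanged, so the equation makes sense on nonorientable surfaces. A unitary change of coordinates in $\C^2$ adds a constant to $\theta$. We also note that
\begin{equation}\label{gauge}
e^{-i\theta/2}D(e^{i\theta/2}\Psi)=\Psi_x+K\Psi_y+\tfrac12(\theta_x+\theta_yK)\,i\Psi .
\end{equation}
If the induced metric is $\lambda^2(dx^2+dy^2)$, then $Q(f)=\int(\Delta f)^2dA+\int M(f)$, where
\begin{equation}\label{M}
M(f)=\lambda^{-2}\left((f_k\theta_k)^2-2\lambda^{-2}A_{klm}f_kf_l\theta_m\right)dx\,dy .
\end{equation}

We begin with the conservation laws.

\begin{lem}\label{noether}
Let $X$ be any smooth map to $\C^2$. Let $f\in W$, and regard its Hessian as a Hermitian $2\times2$ matrix $H_f$. Put
\begin{align*}
\varpi_f&=f(X)\,(\theta_x\,dy-\theta_y\,dx)-\langle\nabla f(X),iK_\theta\,dX\rangle,\\
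R_f(X)&=(\theta_x+\theta_yK_\theta)\nabla f(X)+(\operatorname{tr}H_f)\,iX_x .
\end{align*}
Then
\[
d\varpi_f=\langle R_f(X),DX\rangle\,dx\wedge dy,\qquad
d\langle iX,dX\rangle=2\langle K_\theta iX_x,DX\rangle\,dx\wedge dy .
\]
\end{lem}

\begin{proof}
Diagonalizing $H_f$ by $SU(2)$ shows that $H_fK+KH_f=(\operatorname{tr}H_f)K$. Since $\theta$ is harmonic and $dK_\theta=iK_\theta\,d\theta$, the coefficient of $d\varpi_f$ is
\[
\langle\nabla f,\theta_xX_x+\theta_yX_y+K_\theta(\theta_xX_y-\theta_yX_x)\rangle-(\operatorname{tr}H_f)\langle X_x,iK_\theta X_y\rangle .
\]
This equals $\langle\nabla f,(\theta_x-\theta_yK_\theta)DX\rangle+(\operatorname{tr}H_f)\langle iX_x,DX\rangle$, which is the first identity. For the second, substitute $X_y=K_\theta X_x-K_\theta DX$ into $2\langle iX_x,X_y\rangle$.
\end{proof}

The form $\varpi_f$ changes sign with the orientation, so its flux across a co-oriented curve is well defined.

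\medskip
\noindent\textbf{Product tori.} By a product torus we mean the image, under a rigid motion, of the torus $T$ parametrized by
\[
X^0=(\rho_1e^{ix/\rho_1},\rho_2e^{iy/\rho_2}),\qquad \theta^0=\pi+x/\rho_1+y/\rho_2 .
\]
Let $I(T)\subset W$ be the space of polynomials vanishing on $T$. It is spanned by $|z_1|^2-\rho_1^2$ and $|z_2|^2-\rho_2^2$. Write $e_1=X^0_x$ and $e_2=X^0_y$. Part (a) of the next lemma is due to Oh.

\begin{lem}\label{torus}
{\rm(a)} The torus $T$ is strictly stable.

{\rm(b)} The kernel of $D$ on $T$, and the orthogonal complement $\mathcal C$ of its range, have real dimension $8$ and consist of trigonometric polynomials. The space $\mathcal C$ is spanned by $e_2$, $ie_2$ and the $R_f(X^0)$ with $f\in W$. If $f\in I(T)$, then $R_f(X^0)\in\R\, ie_2$.
\end{lem}

\begin{proof}
On the Fourier mode $e^{i(m_1x/\rho_1+m_2y/\rho_2)}$ the form $Q$ has eigenvalue $d(m)d(-m)$, where
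\[
d(m)=m_1(m_1+1)/\rho_1^2+m_2(m_2-1)/\rho_2^2\ge0 .
\]
It vanishes only for $m=0,\pm(1,0),\pm(0,1),\pm(1,-1)$. This gives (a).

Next, $K_\theta e_1=e_2$, so
\begin{multline*}
D(v_1e_1+\bar v_2e_2)=\big((\partial_x+i/\rho_1)v_1-(\partial_y-i/\rho_2)v_2\big)e_1\\
+\overline{(\partial_yv_1+\partial_xv_2)}\,e_2 .
\end{multline*}
On each mode this is given by a nonzero complex $2\times2$ matrix with determinant $-d(m)$, and $d(m)=0$ for exactly four modes. This gives the dimensions, and shows that $\C e_2\subset\mathcal C$.

By Lemma \ref{noether}, $\int_T\langle R_f(X),DX\rangle=0$ for every $X$. Differentiating at $X^0$ shows that $R_f(X^0)\in\mathcal C$. If $f$ is a linear function plus $\operatorname{Re}(cz_1\bar z_2)$, then $R_f(X^0)=(\rho_1^{-1}+\rho_2^{-1}K_\theta)\nabla f$. These elements form a space of dimension $6$, and their coefficients in the frame $e_1,e_2$ have mean zero. Together with $\C e_2$ they span $\mathcal C$. Finally, $f=|z_1|^2$ gives $2i(\rho_1/\rho_2)e_2$, and $f=|z_2|^2$ gives $-2i(\rho_2/\rho_1)e_2$.
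\end{proof}

\noindent\textbf{Spirals.} For $|\beta|<1$ let $\mu=\sqrt{1-\beta^2}$ and $\nu=(\mu+i\beta)^{-1/2}$. In polar coordinates $x+iy=re^{i\phi}$, and for $v\in\C^2$, the map
\begin{equation}\label{spiral}
Y=\nu\,e^{i\theta_0/2}\,r^{\mu+i\beta}\,(\cos\phi+\sin\phi\,K)v
\end{equation}
solves $DY=0$ with $\theta=\theta_0+2\beta\log r$. By $SU(2)$ invariance it is enough to check this for $v=(1,0)$, where it is immediate. In that case $Y$ is a complex function of $r$ times $(\cos\phi,\sin\phi)$. Wherever it is a graph, it is a radial solution in the sense of \cite{CW}.

The conformal factor is $\lambda=|v|r^{\mu-1}$. With $s=\log r$ we have $Y_s=(\mu+i\beta)Y$, hence $A_{kls}=\beta\langle Y_k,Y_l\rangle$ in the coordinates $(s,\phi)$. So \eqref{M} becomes
\begin{equation}\label{Mspiral}
M_Y(f)=-4\beta^2\lambda^{-2}r^{-4}f_\phi^2\,dx\,dy .
\end{equation}

\noindent\textbf{Necks.} Let $\alpha_1,\alpha_2\in(0,\pi)$ satisfy
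\begin{equation}\label{angles}
\alpha_1+\alpha_2=\pi+4\delta,\qquad\delta>0 .
\end{equation}
Put $\psi_k=\alpha_k-2\delta$. Then $\psi_k\in(0,\pi)$ and $\psi_1+\psi_2=\pi$. The Lawlor neck
\[
N(s,\phi)=\big(2\cosh(s+i\psi_1/2)\cos\phi,\ 2\cosh(s+i\psi_2/2)\sin\phi\big)
\]
solves $DN=0$ with $\theta=\pi/2$. It is embedded and avoids the origin, because the argument of $\cosh(s+i\psi_k/2)$ increases strictly from $-\psi_k/2$ to $\psi_k/2$. Using $N_{ss}=N=-N_{\phi\phi}$, we find
\begin{equation}\label{Ndata}
\begin{gathered}
\lambda^2=2(\cosh2s-\cos\psi_1\cos2\phi),\\
A_{sss}=-A_{s\phi\phi}=-2\sin\psi_1,\qquad A_{ss\phi}=0 .
\end{gathered}
\end{equation}

The following inequality is the reason that our surfaces are stable. Its first term will come from the Lawlor neck, and its second from the two spirals attached to it.

\begin{lem}\label{neckform}
Let $\kappa\in\R$, let $a^\pm\in\R^2$, and put
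\begin{equation}\label{F}
F=\kappa s+(a_1^+e^s+a_1^-e^{-s})\cos\phi+(a_2^+e^s+a_2^-e^{-s})\sin\phi .
\end{equation}
Let $P^\pm\in H^1([0,\delta],\R^2)$ satisfy $|P^\pm(0)|=|a^\pm|$ and $P^\pm(\delta)=0$. Then
\[
q=-4\int_{\R\times S^1}\lambda^{-4}A_{kls}F_kF_l\,ds\,d\phi+4\pi\sum_\pm\int_0^\delta\left(|(P^\pm)'|^2-|P^\pm|^2\right)
\]
is positive, unless $F=0$ and $P^\pm=0$.
\end{lem}

\begin{proof}
Let $h=\cosh2s-\cos\psi_1\cos2\phi$. By \eqref{Ndata}, the first term of $q$ is $2\sin\psi_1\int h^{-2}(F_s^2-F_\phi^2)$. The three terms of \eqref{F} do not interact in this integral, by the symmetries $\phi\mapsto\phi+\pi$ and $\phi\mapsto-\phi$.

Differentiate $\int_0^{2\pi}(B-C\cos2\phi)^{-1}d\phi=2\pi(B^2-C^2)^{-1/2}$ in $B$ and in $C$, and then substitute $\sinh2s$ for $s$. This gives
\[
\int h^{-2}=\frac{2\pi}{\sin^2\psi_1},\qquad\int h^{-2}\cosh2s\cos2\phi=\frac{2\pi\cos\psi_1}{\sin^2\psi_1}.
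\]
For the $\cos\phi$ term of $F$ we have
\[
F_s^2-F_\phi^2=\big((a_1^+)^2e^{2s}+(a_1^-)^2e^{-2s}\big)\cos2\phi-2a_1^+a_1^- .
\]
For the $\sin\phi$ term the same formula holds with $a_2^\pm$ and with $-\cos2\phi$. Since $\cos\psi_2=-\cos\psi_1$, the first term of $q$ equals
\[
\frac{4\pi}{\sin\psi_1}\Big(\kappa^2+\sum_{k=1}^2\big[\cos\psi_k\big((a_k^+)^2+(a_k^-)^2\big)-2a_k^+a_k^-\big]\Big).
\]
Since $\delta<\pi/4$, we have $\int_0^\delta(|P'|^2-|P|^2)\ge\cot\delta\,|P(0)|^2$ whenever $P(\delta)=0$. Equality holds only for $P(\varsigma)=P(0)\sin(\delta-\varsigma)/\sin\delta$. Thus
\[
\frac q{4\pi}\ge\frac{\kappa^2}{\sin\psi_1}+\sum_{k=1}^2\Big(\cot\delta-\tan\frac{\psi_k}2\Big)\big((a_k^+)^2+(a_k^-)^2\big).
\]
The coefficients are positive because $\delta+\psi_k/2=\alpha_k/2<\pi/2$.
\end{proof}

\section{Jammed configurations of product tori}

Let $(\Pi_-,\Pi_+)$ be an ordered pair of transverse Lagrangian planes. In suitable unitary coordinates, $\Pi_\pm$ is the image of
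\begin{equation}\label{normal}
L_\pm(x+iy)=(e^{\pm i\alpha_1/2}x,\ \pm e^{\pm i\alpha_2/2}y),\qquad\alpha_1,\alpha_2\in(0,\pi).
\end{equation}
Exchanging the planes replaces $\alpha_k$ by $\pi-\alpha_k$. So if $\alpha_1+\alpha_2\ne\pi$, exactly one of the two orders satisfies \eqref{angles}. For that order, $L_\pm$ has phase $\pi/2\pm2\delta$.

A \emph{configuration} is a list of product tori $T_1,\dots,T_m$, with repetitions allowed, and a finite set $J$ of \emph{contacts}. A contact $j$ consists of two indices $j^-,j^+$ and a point $p_j$ at which $T_{j^-}$ and $T_{j^+}$ meet transversally, with tangent planes $(\Pi_-,\Pi_+)$ satisfying \eqref{angles}. We think of it as an arrow from $T_{j^-}$ to $T_{j^+}$.

If the tori are oriented, the contact is \emph{coherent} when $L_+$ and $L_-$ both preserve, or both reverse, the orientations. This says that the intersection point has a certain sign, the same for all contacts. At a coherent contact the phases of the two oriented tori differ by $4\delta$ modulo $2\pi$.

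Define
\[
\Lambda:W^m\to\R^J,\qquad(\Lambda f)_j=f_{j^+}(p_j)-f_{j^-}(p_j).
\]
Its kernel contains the space $\mathcal T$ of tuples $f$ for which there is a single $g\in W$ with $f_a-g\in I(T_a)$ for all $a$. We call the configuration \emph{jammed} if its contacts connect all of the tori, and if
\begin{equation}\label{jam}
(\Lambda f)_j\ge0\text{ for all }j\quad\Longrightarrow\quad f\in\mathcal T .
\end{equation}
A jammed configuration stays jammed when contacts are added.

Let $\mathcal H$ be the complex span of $1,z_1,z_2$. Our configurations will also satisfy
\begin{equation}\label{generic}
\bigcap_{a\ge2}\big(\mathcal H+I(T_a)\otimes\C\big)=\mathcal H .
\end{equation}
This is an open condition, and it implies that $\bigcap_{a\ge2}I(T_a)=0$. When it holds, $\mathcal T$ is the direct sum of the diagonal copy of $W$ and the spaces $I(T_a)$. So $\mathcal T$ varies continuously with the tori. Contacts persist under small changes of the tori, by transversality. By compactness of the unit sphere of $\mathcal T^\perp$, so does \eqref{jam}.

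\begin{lem}\label{base}
There is a jammed configuration of $32$ oriented tori with coherent contacts that satisfies \eqref{generic}.
\end{lem}

\begin{proof}
Let $\mathcal P\subset\C$ consist of $0$ and the cube roots of unity. Any three of its points lie on a circle. This gives four circles $C$, with distinct centers, and three of them pass through each point of $\mathcal P$ at angles $\pi/3$.

Let $\mathcal P'$ be obtained from $\mathcal P$ by moving $0$ slightly, and let $C'$ denote its four circles. At each point of $\mathcal P'$, the angles between consecutive circles are close to $\pi/3$ but are not all equal. Indeed, sending that point to infinity identifies them with the angles of a triangle. The triangle is not equilateral, because the cross ratio has changed.

Take the $16$ tori $C\times C'$, each with both orientations. Take all coherent contacts at points of $\mathcal P\times\mathcal P'$. Modulo $\mathcal H$, the space $I(C\times C')\otimes\C$ is spanned by $|z_1|^2-c\bar z_1$ and $|z_2|^2-c'\bar z_2$, where $c,c'$ are the centers. So \eqref{generic} holds.

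We claim that at each point of $\mathcal P\times\mathcal P'$, any two of the $18$ oriented tori through the point are joined by a directed path of contacts at that point. First ignore orientations. Number the tangent lines counterclockwise as $\ell_i$ and $\ell'_k$, with $i,k\in\mathbb Z/3$. Let $\gamma_k$ be the angle from $\ell_k'$ to $\ell'_{k+1}$, and write $(i,k)$ for the plane $\ell_i\times\ell_k'$.

The angles from $(i,k)$ to $(i-1,k-1)$ are $2\pi/3$ and $\pi-\gamma_{k-1}$, so there is an arrow in this direction. These arrows form three directed triangles, labelled by $i-k$. The angles from $(i,k)$ to $(i-1,k+1)$ are $2\pi/3$ and $\gamma_k$. So there is an arrow forward if $\gamma_k>\pi/3$, and backward if $\gamma_k<\pi/3$. Both cases occur as $k$ varies with $i-k$ fixed. Hence any two of the nine planes are joined by a directed path.

Each arrow lifts to a coherent contact from either orientation of its initial plane. Around a directed triangle the numbers $4\delta$ add up to $4\pi-3\pi=\pi$, so the lifted path returns with the opposite orientation. This proves the claim, and shows that the contacts connect the tori.

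Now suppose that $\Lambda f\ge0$. By the claim, all the $f_a$ belonging to tori through a point of $\mathcal P\times\mathcal P'$ take the same value there. Let $V$ be the real span of $1,\operatorname{Re}z,\operatorname{Im}z,|z|^2$. Neither $\mathcal P$ nor $\mathcal P'$ lies on a circle or a line, so the $16$ common values are those of a unique $g\in V\otimes V$. Note that $W\subset V\otimes V$. On $C\times C'$, an element of $V\otimes V$ is real affine in each variable, so it is determined by its values at the nine points of $\mathcal P\times\mathcal P'$ there. Hence $g=f_a$ on $T_a$.

Let $g_0,g_1,g_2,g_3$ be the coefficients of $z_1z_2$, $|z_1|^2z_2$, $z_1|z_2|^2$ and $|z_1z_2|^2$ in $g$. On $C$ we have $|z|^2=\bar cz+c\bar z+\text{const}$. So the coefficient of $z_1z_2$ in the restriction of $g$ to $C\times C'$ is
\[
g_0+g_1\bar c+g_2\bar c'+g_3\bar c\,\bar c' .
\]
This vanishes, because $f_a\in W$. As there are four choices of $c$ and four of $c'$, all four coefficients vanish. Since $g$ is real, $g\in W$. Thus $f\in\mathcal T$.
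\end{proof}

\begin{prop}\label{config}
For every sufficiently large $k$ there are jammed configurations satisfying \eqref{generic}, with distinct points $p_j$, of each of the following kinds.
\begin{enumerate}
\item There are $2k$ contacts, no three tori have a common point, and every intersection point of two tori is a contact.
\item The tori are oriented, and there are $k-1$ contacts, all coherent.
\end{enumerate}
\end{prop}

\begin{proof}
Rigid motions act transitively on affine Lagrangian planes with a marked point. By parametric transversality, we can move the tori of any list slightly so that they meet transversally, with $\alpha_1+\alpha_2\ne\pi$, and without triple points. We call this general position. Put the configuration of Lemma \ref{base} in general position. It stays jammed.

Call a torus $T'$, oriented like $T_1$, a \emph{copy} of $T_1$ if it is so close to $T_1$ that it meets $T_2,\dots,T_{32}$ in the same way, and the configuration stays jammed when $T'$ replaces $T_1$. Adding any number of copies, with their coherent contacts with $T_2,\dots,T_{32}$, gives a jammed configuration. Indeed, if $\Lambda f\ge0$, then \eqref{jam} provides one $g\in W$ for $T_1$ and one for each copy. These polynomials agree on $T_2,\dots,T_{32}$, so they are equal by \eqref{generic}.

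Two closed oriented surfaces in $\C^2$ have intersection number zero. So $T_1$ meets the other $31$ tori in an even number $2d>0$ of points, and $d$ of these are coherent contacts.

Changing the radii of $T_1$ gives any number of pairwise disjoint copies, all disjoint from $T_1$. We may replace one of them by a pair, consisting of itself and its image under a very short flow of some $g\in W$. If $g$ is Morse on the torus, the two members of the pair meet transversally, once for each critical point. In angular coordinates, $\cos\phi_1+\cos\phi_2$ has four critical points, and $\cos\phi_1+\cos\phi_2+\cos(\phi_1-\phi_2)$ has six. Both are Morse, and both are restrictions of elements of $W$. A final small motion restores general position without changing these counts.

For (1), use all intersection points. Their number is even, and we can increase it in steps of $2d$, $4d+4$ and $4d+6$. These have greatest common divisor $2$, so every large even number occurs. For (2), a single copy adds $d$ coherent contacts. A pair, with one of its own coherent contacts, adds $2d+1$. So every large number occurs.
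\end{proof}

\section{Existence of solutions near a jammed configuration}

Fix a jammed configuration whose points $p_j$ are distinct. Let $\Sigma$ be the closed connected surface obtained by joining the tori with a neck at each contact. Then $\chi(\Sigma)=-2|J|$. The construction below shows that $\Sigma$ is orientable if all contacts are coherent.

\begin{prop}\label{exist}
For all small $t>0$ there is a Hamiltonian stationary Lagrangian immersion $X=X_t:\Sigma\to\C^2$, which converges to the union of the tori as $t\to0$ in the way described in Lemma \ref{shape}. If the configuration is of kind {\rm(1)} in Proposition \ref{config}, then $X$ is an embedding.
\end{prop}

We first prescribe the conformal structure and the phase in terms of finitely many parameters. We then solve the linear equation $DX=0$ up to finitely many errors, and choose the parameters to remove the errors. Constants $C,c>0$ are independent of $t$ and of the parameters.

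\medskip
\noindent\textbf{The conformal structure and the phase.} By \eqref{jam}, $\ker\Lambda=\mathcal T$, and the range of $\Lambda$ meets the closed positive orthant only at $0$. By Stiemke's lemma, a standard consequence of the separation theorem, there is a vector $\beta^0\in\R^J$ with positive entries that is orthogonal to the range of $\Lambda$.

Let $\R^m\subset W^m$ be the tuples of constants, and let $\mathcal F$ be a complement of $\mathcal T+\R^m$ in $W^m$. Let $\mathcal B$ be the orthogonal complement of $\Lambda(\R^m)$ in the range of $\Lambda$. Then
\begin{equation}\label{pairing}
\text{the pairing }\ \mathcal B\times\mathcal F\to\R,\quad(b,f)\mapsto b\cdot\Lambda f,\ \text{ is nondegenerate.}
\end{equation}
Our parameters are $\tau\in\R^m$, points $\xi_j^\pm\in T_{j^\pm}$, a vector $b\in\mathcal B$, and $\sigma\in\R^J$. They range over a small fixed closed ball $\mathbb B$, centered at $\tau=0$, $\xi_j^\pm=p_j$, $b=0$, $\sigma=0$. Put
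\[
\beta=t(\beta^0+b).
\]
Its entries are comparable to $t$.

On $T_a$, let $X_a^0$, $\theta_a^0$ and $(x,y)$ be as in section 2. Give $T_a$ the flat metric in which $\partial_x$ and $\partial_y+\tau_a\partial_x$ are orthonormal, and compute $D$ in this frame. Since $\beta\perp\Lambda(\R^m)$, the numbers $\pm\beta_j$ attached to the marked points $\xi_j^\pm$ of $T_a$ add up to zero. So there is a unique function $u_a$ of mean zero that is harmonic away from these points and equals $\pm2\beta_j\log r$ plus a harmonic function near $\xi_j^\pm$. Here $r$ is the distance to the marked point. The phase on $T_a$ will be
\[
\theta=\theta_a^0+u_a .
\]

Fix a contact, and drop the index $j$. Use the unitary coordinates of \eqref{normal}. Choose isometric coordinates $\zeta_\pm$ centered at $\xi^\pm$ and depending smoothly on the parameters, so that at the center of $\mathbb B$ the tori are given by $p+L_\pm\zeta_\pm+O(|\zeta_\pm|^2)$. With the orientations of these coordinates,
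\[
\theta=\pm2\beta\log|\zeta_\pm|+\operatorname{Re}h_\pm(\zeta_\pm).
\]
The functions $h_\pm$ are holomorphic and uniformly bounded on a fixed disc, and $\theta_\pm=h_\pm(0)$ is real and close to $\pi/2\pm2\delta$. Put
\[
w_\pm=\zeta_\pm\exp\Big(\pm\frac{h_\pm(\zeta_\pm)-\theta_\pm}{2\beta}\Big),\qquad
\eps=\exp\Big(-\frac{\theta_+-\theta_-}{4\beta}\Big).
\]
For $|\zeta_\pm|\le4t^2$ we have $w_\pm=\zeta_\pm(1+O(|\zeta_\pm|/t))$. So $w_\pm$ is a coordinate there, and $\theta=\theta_\pm\pm2\beta\log|w_\pm|$. Note that
\begin{equation}\label{eps}
\eps\le e^{-c/t},\qquad(1-\mu)\log(1/\eps)\le Ct,
\end{equation}
where $\mu=\sqrt{1-\beta^2}$.

Remove the discs $|w_\pm|\le\eps^2/(3t^2)$. Identify the remaining parts of the discs $|w_\pm|<3t^2$ by
\[
w_+w_-=\eps^2e^{i\sigma}.
\]
By the choice of $\eps$, the two phases agree. Doing this at every contact gives $\Sigma$ a conformal structure and a harmonic phase. On a neck we write $w_+=\eps e^{s+i\phi}$, so that
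\begin{equation}\label{neckphase}
\theta=\tfrac12(\theta_++\theta_-)+2\beta s .
\end{equation}
The circles $s=0$, which we call waists, cut $\Sigma$ into pieces $\Sigma_a\subset T_a$.

\medskip
\noindent\textbf{The linear problem.} Let $C^{k,1/2}_\gamma$ be the weighted H\"older space on the punctured torus $T_a$. Its norm controls the $C^{k,1/2}$ norm away from the marked points, and that of $r^{-\gamma}\Psi$ on all small dyadic annuli rescaled to unit size. We identify these spaces for different parameters by a smooth family of diffeomorphisms respecting the coordinates $\zeta_\pm$.

Near $\xi^\pm$ define
\[
Sv=\nu\,e^{i\theta/2}r^\mu(\cos\phi+\sin\phi\,K)v,\qquad\zeta_\pm=re^{i\phi},
\]
where $\nu$ is formed from $\pm\beta$ as in \eqref{spiral}. We look for maps on the punctured tori of the form
\begin{equation}\label{ansatz}
U_a=\sum_{\text{marked points}}\eta\,(c+Sv)+e^{iu_a/2}\Psi,\qquad\Psi\in C^{2,1/2}_{3/2}.
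\end{equation}
Here $\eta$ is a fixed cutoff equal to $1$ near the marked point, and there is one pair $c,v\in\C^2$ for each marked point.

By \eqref{gauge} and \eqref{spiral}, with $h=\operatorname{Re}h_\pm$,
\[
e^{-i\theta/2}D(Sv)=\tfrac12(h_x+h_yK)\,i\nu\,r^\mu(\cos\phi+\sin\phi\,K)v .
\]
Also $|\nabla^lu_a|\le C_l\,t\,r^{-l}$ for $l\ge1$. It follows that
\[
(c,v,\Psi)\longmapsto e^{-iu_a/2}DU_a\in C^{1,1/2}_{1/2}
\]
is a bounded operator. It depends continuously in norm on the parameters and on $t$, up to and including $t=0$.

At $t=0$ and $\tau=0$, this operator has the kernel and cokernel described in Lemma \ref{torus}. To see this, note that an element of $C^{1,1/2}_{1/2}$ lies in $C^{0,1/2}(T_a)$ and vanishes at the marked points. If it is orthogonal to $\mathcal C$, it equals $DU$ for some $U\in C^{1,1/2}(T_a)$. At a marked point $U_y=K_\theta U_x$, so Taylor's formula gives $U=c+Sv+O(r^{3/2})$. Schauder estimates on dyadic annuli then put $U$ in the form \eqref{ansatz}.

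Fix a nonzero cutoff $\eta_0\ge0$ on each torus, supported away from the marked points and from the supports of the $\eta$. Let $\mathcal C_a$ be the cokernel from Lemma \ref{torus}. At each contact let $\chi_\pm$ be a standard cutoff in $|w_\pm|/t^2$, equal to $1$ for $|w_\pm|\le t^2$ and to $0$ for $|w_\pm|\ge2t^2$. Write $U_\pm,c_\pm,v_\pm$ for the data on the two sides. We solve the following system for the $U_a$ and for $E_a\in\eta_0\,\mathcal C_a$:
\begin{equation}\label{system}
\begin{gathered}
DU_a=E_a-\sum_{\xi^\pm\in T_a}[D,\chi_\pm](U_\mp-c_\mp),\\
\int_{T_a}\eta_0\langle U_a-X_a^0,V\rangle=0\quad\text{for all $V$ in the kernel from Lemma \ref{torus}.}
\end{gathered}
\end{equation}

Without the commutator terms, the system is invertible at $t=0$, $\tau=0$. This is because a nonzero trigonometric polynomial cannot vanish on the support of $\eta_0$. The commutator $[D,\chi_\pm]$ has order zero and is supported where $t^2\le|w_\pm|\le2t^2$. There $|w_\mp|\le\eps^2/t^2$. So the commutator terms define an operator of norm at most $C\eps t^{-C}$, which tends to zero by \eqref{eps}. This operator is continuous in the parameters, since it has one derivative to spare.

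Hence, if $\mathbb B$ and $t$ are small, \eqref{system} has a unique solution. The data $(c,v,\Psi,E)$ are continuous in the parameters and converge uniformly on $\mathbb B$ as $t\to0$. In the limit, $U_a$ is a smooth map $U_a^\tau$ on the whole torus. It depends only on $\tau_a$, and does so smoothly. For $\tau_a=0$ we have $U_a^\tau=X_a^0$ and $E_a=0$.

Define $X=U_a$ away from the necks. On a neck, define
\begin{equation}\label{glue}
X=c_\pm+\chi_-(U_+-c_+)+\chi_+(U_--c_-),
\end{equation}
using $c_+$ on the side $s\ge0$ and $c_-$ on the side $s\le0$. Then $DX=E_a$ on $\Sigma_a$, and $X$ is smooth on $\Sigma$ except for the constant jumps $c_+-c_-$ across the waists.

By \eqref{ansatz}, \eqref{eps} and \eqref{neckphase}, on compact sets of the $(s,\phi)$ cylinder,
\begin{equation}\label{blowup}
\frac{X-c_\pm}\eps\longrightarrow e^{i(\theta_++\theta_-)/4}\big(e^se^{\phi K}v_++e^{-s}e^{(\sigma-\phi)K}v_-\big)
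\end{equation}
in $C^2$ as $t\to0$, uniformly on $\mathbb B$. On the right, $\theta_\pm$ and $v_\pm$ denote their values at $t=0$. If $\tau=0$ and $\xi^\pm=p$, then $e^{i\theta_\pm/2}(x+yK)v_\pm=L_\pm(x+iy)$, and the limit is
\begin{multline}\label{twisted}
e^s\big(e^{i\psi_1/2}\cos\phi,\ e^{i\psi_2/2}\sin\phi\big)\\
+e^{-s}\big(e^{-i\psi_1/2}\cos(\phi-\sigma),\ e^{-i\psi_2/2}\sin(\phi-\sigma)\big).
\end{multline}
For $\sigma=0$ this is the Lawlor neck $N$.

\medskip
\noindent\textbf{The choice of parameters.} Let $\Gamma_j$ be the waist of neck $j$, oriented by $\phi$, and evaluate $X$ on it from the side $s\ge0$. We impose the following equations:
\begin{align}
&\int_{T_a}\langle E_a,\partial_yX_a^0\rangle=0&&\text{for all }a,\label{e1}\\
&c_{j,+}-c_{j,-}=0&&\text{for all }j,\label{e2}\\
&\frac1{4\pi t}\sum_j\int_{\Gamma_j}\varpi_{f_{j^+}-f_{j^-}}=0&&\text{for all }f\in\mathcal F,\label{e3}\\
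&\eps_j^{-2}\int_{\Gamma_j}\langle iX,dX\rangle=0&&\text{for all }j.\label{e4}
\end{align}
There are as many equations as parameters. As $t\to0$, their left sides converge uniformly on $\mathbb B$ to smooth functions, which we now examine.

The limit of \eqref{e1} depends only on $\tau_a$. Differentiating $DU_a^\tau=E_a$ at $\tau_a=0$ gives $D\dot U_a+\partial_yX_a^0=\dot E_a$. Since $\partial_yX^0_a\in\mathcal C_a$, the derivative of \eqref{e1} is the area of $T_a$.

The limit of \eqref{e2} is $U^\tau_{j^+}(\xi_j^+)-U^\tau_{j^-}(\xi_j^-)$. Its derivative in $(\xi_j^+,\xi_j^-)$ is invertible, by transversality.

On $\Gamma_j$ the phase is constant, and $X-c_{j,+}$ and $X_\phi$ are $O(\eps_j)$. So
\[
\int_{\Gamma_j}\varpi_g=4\pi\beta_j\,g(c_{j,+})+O(\eps_j).
\]
Hence the limit of \eqref{e3} is $\sum_j(\beta^0+b)_j(f_{j^+}-f_{j^-})(c_{j,+})$. For $\tau=0$ and $\xi_j^\pm=p_j$ this equals $b\cdot\Lambda f$. By \eqref{pairing}, its derivative in $b$ is invertible.

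The limit of \eqref{e4} is computed from \eqref{blowup}. For $\tau=0$ and $\xi_j^\pm=p_j$, formula \eqref{twisted} shows that it equals $-4\pi\sin\psi_1\sin\sigma_j$.

So the limiting map vanishes at the center of $\mathbb B$. Its derivative there is block triangular in the order $\tau,\xi,b,\sigma$, with invertible diagonal blocks. By the Brouwer degree, \eqref{e1}--\eqref{e4} have a solution for every small $t$, and we can choose the solutions to converge to the center of $\mathbb B$. We fix such a choice. By \eqref{e2}, $X$ is now a smooth map on $\Sigma$, and we write $c=c_+=c_-$ on each neck.

\begin{lem}\label{noerror}
For small $t$, all the $E_a$ vanish.
\end{lem}

\begin{proof}
Integrate the first identity of Lemma \ref{noether} over the pieces $\Sigma_a$. For $f\in W^m$ this gives
\[
\sum_a\int_{T_a}\langle R_{f_a}(X),E_a\rangle=-\sum_j\int_{\Gamma_j}\varpi_{f_{j^+}-f_{j^-}} .
\]
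The right side is zero if $f\in\mathcal F$, by \eqref{e3}. It is also zero if $f$ is diagonal. The second identity and \eqref{e4} give $\int_{T_a}\langle K_\theta iX_x,E_a\rangle=0$ for each $a$. We also have \eqref{e1}.

Thus $E=(E_a)$ is annihilated by certain linear functionals on the fixed space $\bigoplus_a\eta_0\mathcal C_a$. As $t\to0$, these converge to the pairings with
\[
\big(R_{f_a}(X_a^0)\big)_a\ \ (f\in\mathcal F\text{ or $f$ diagonal}),\qquad-i\,\partial_yX_a^0,\qquad\partial_yX_a^0 .
\]
Now $W^m$ is spanned by $\mathcal F$, the diagonal, $\R^m$ and the spaces $I(T_a)$. Constants have $R_f=0$. So by Lemma \ref{torus}(b), the elements listed span $\bigoplus_a\mathcal C_a$. The limiting functionals therefore have no common kernel, and the same holds for small $t$.
\end{proof}

Hence $DX=0$ on $\Sigma$. We next describe the shape of this solution.

\begin{lem}\label{shape}
As $t\to0$ the following hold.
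\begin{enumerate}
\item[(a)] Away from the contacts, $X\to X_a^0$ locally in $C^2$.
\item[(b)] On each neck, $\beta\log(1/\eps)\to\delta$, and $(X-c)/\eps\to N$ locally in $C^2$.
\item[(c)] There is a fixed small $r_0$ such that on each side of a neck, for $\zeta=\zeta_\pm$ and $\eps\le r=|\zeta|\le r_0$,
\[
|\nabla^l(X-c-Y)|\le C\big(r^{3/2-l}+\eps^2r^{-1-l}\big),\qquad l=0,1,2 .
\]
Here $Y$ is the spiral \eqref{spiral} with data $\pm\beta$, $\theta_\pm$, $v_\pm$. Uniformly on this range, $Y=r^{\pm i\beta}(L_\pm\zeta+o(r))$, with the corresponding estimate for first derivatives.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the convergence of the solution of \eqref{system}. Part (b) follows from the definition of $\eps$ and from \eqref{blowup} and \eqref{twisted}.

For (c), note that $Sv-Y=O(r^{1+\mu})$ and $e^{iu_a/2}\Psi=O(r^{3/2})$, with the corresponding bounds on two derivatives. The remaining term of \eqref{glue} is $\chi_\pm(U_\mp-c)=O((\eps^2/r)^\mu)$, again with derivatives. By \eqref{eps}, $\varrho^{\mu-1}\to1$ uniformly for $\eps^2\le\varrho\le1$. This gives the estimate, and also the description of $Y$.
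\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Take $r_0$ small and $R$ large. Apply (a) for $r\ge r_0$, (c) for $R\eps\le r\le r_0$, and (b) on the rest of each neck. This shows that $X$ is an immersion, so it is Lagrangian and Hamiltonian stationary. It also shows that for $\eps\le r\le r_0$ the conformal factor in the coordinate $\zeta$ satisfies
\begin{equation}\label{lambda}
C^{-1}\le\lambda\le C,\qquad\lambda=1+O(r^{1/2}+\eps^2r^{-2})+o(1),
\end{equation}
and that $|X-c|$ is comparable to $r$ there.

Suppose the configuration is of kind (1), and that two distinct points have the same image along a sequence $t\to0$. By (a), we may assume that the common image tends to some $p_j$, and that both points run into the corresponding neck. Let $\varrho\to0$ be the distance from their image to $c$. If $\varrho/\eps$ stays bounded, then (b) contradicts the embeddedness of $N$.

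Otherwise we may assume that $\varrho/\eps\to\infty$ and $\beta\log(1/\varrho)\to\varsigma\in[0,\delta]$. After rescaling by $1/\varrho$, part (c) shows that the two sides converge in $C^1$, away from the origin, to linear parametrizations of the planes $e^{\mp i\varsigma}\Pi_\pm$. The angles between these planes are $\alpha_k-2\varsigma\in[\psi_k,\alpha_k]\subset(0,\pi)$. So they meet only at the origin, which is again a contradiction.
\end{proof}

\section{Stability of the solutions}

\begin{prop}\label{stable}
For small $t$, the immersion of Proposition \ref{exist} is strictly stable.
\end{prop}

\begin{proof}
Let $\Omega\subset\Sigma$ be the part where the distance to the marked points is at least $r_0/2$. Adding an element of $W\circ X$ to $f$ does not change $Q(f)$. So if the proposition fails, then along a sequence $t\to0$ there are nonzero functions $f$ with $Q(f)\le0$ that are orthogonal to $W\circ X$ in $L^2(\Omega)$. We normalize them by
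\begin{equation}\label{norm}
\int_\Sigma(\Delta f)^2dA+\int_\Omega f^2dA+\sum_j\beta_j\eps_j^{-2}\int_{\{|s|\le2\}_j}|\nabla f|^2dA=1,
\end{equation}
where $\{|s|\le2\}_j$ is the middle of neck $j$. We pass to subsequences without comment.

\medskip
\noindent\emph{Step 1: estimates along a neck.} Fix a neck. Subtracting a suitable constant, put $F_t=\sqrt\beta\,(f-\text{const})/\eps$, regarded as a function on the surface rescaled by $1/\eps$. By \eqref{norm}, its Laplacian has $L^2$ norm at most $\sqrt\beta$, and it is bounded in $H^1(\{|s|\le2\})$.

Now fix one side of the neck, with coordinate $\zeta=re^{i\phi}$. In this step $\nabla$ and $\Delta_0$ refer to the flat metric $|d\zeta|^2$. Interior estimates and the trace theorem, applied to $f$ on $\Omega$ and to $F_t$ on $\{|s|\le2\}$, give
\begin{equation}\label{traces}
\int_{r=r_0}|\nabla f|^2d\phi\le C,\qquad\int_{r=\eps}|\nabla f|^2d\phi\le C/\beta .
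\end{equation}

Write $\ell=\log r$ and $f_x-if_y=\sum_kg_k(\ell)e^{ik\phi}$. Then
\[
\Delta_0f=r^{-1}\sum_kn_ke^{i(k+1)\phi},\qquad n_k=g_k'-kg_k .
\]
By \eqref{norm} and \eqref{lambda}, $\sum_k\int|n_k|^2d\ell\le C$. Solve the equation for $g_k$ inward from $r=r_0$ when $k\ge0$, and outward from $r=\eps$ when $k<0$. Let $p(\ell)\in\R^2$ be the mean of $\nabla f$ over the circle of radius $e^\ell$, so that $g_0=p_1-ip_2$. The Cauchy--Schwarz inequality and \eqref{traces} give, for $\eps\le r\le r_0$,
\begin{equation}\label{hardy}
|p|^2\le C|\log r|\le\frac C\beta,\qquad\int_0^{2\pi}|\nabla f-p|^2d\phi\le C\Big(1+\frac{\eps^2}{\beta r^2}\Big).
\end{equation}
Since $\Delta_0f$ is real, $n_{-2}=\bar n_0$. So on any subannulus,
\begin{equation}\label{bessel}
\int(\Delta_0f)^2dx\,dy\ge4\pi\int|p'|^2d\ell .
\end{equation}

\medskip
\noindent\emph{Step 2: three limits.} On the tori, \eqref{norm} and \eqref{hardy} show that $f$ converges weakly in $H^2_{\rm loc}$, away from the contacts, to functions $f_a$. We have $\Delta f_a\in L^2$, and the mean of $|\nabla f_a|^2$ over a circle of radius $r$ about a contact is $O(|\log r|)$. So $f_a$ differs near the contact from an $H^2$ function by a harmonic function with a removable singularity. Thus $f_a\in H^2(T_a)$.

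By \eqref{hardy}, the means of $f$ over the circles $r=\eps$ and $r=r_1$ differ by $O(r_1|\log r_1|^{1/2})+o(1)$. The means over the two circles $|\zeta_\pm|=\eps$ differ by $O(\eps/\sqrt\beta)=o(1)$. Hence
\begin{equation}\label{match}
f_{j^+}(p_j)=f_{j^-}(p_j)\qquad\text{for every }j .
\end{equation}

On each side of a neck, put $P_t(\varsigma)=\sqrt\beta\,p(\log\eps+\varsigma/\beta)$. The interval $0\le\varsigma\le\beta\log(r_0/\eps)$ converges to $[0,\delta]$, and
\[
\int|P_t'|^2d\varsigma=\int|p'|^2d\ell\le C,\qquad\int|P_t|^2d\varsigma=\beta^2\int|p|^2d\ell .
\]
At the right endpoint $P_t=O(\sqrt\beta)$. So $P_t$ converges uniformly, and weakly in $H^1$, to a function $P^\pm$ with $P^\pm(\delta)=0$.

In the middle of a neck, \eqref{hardy} shows that $F_t$ converges weakly in $H^2_{\rm loc}(\R\times S^1)$ to a harmonic function $F$ with
\[
\int_0^{2\pi}(F_s^2+F_\phi^2)\,d\phi\le Ce^{2|s|}.
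\]
Up to a constant, $F$ therefore has the form \eqref{F}. The mean of its gradient with respect to $\zeta_\pm/\eps$ over the unit circle is $(a_1^\pm,\pm a_2^\pm)$. By compactness of the trace, this mean equals $P^\pm(0)$. So $F$ and $P^\pm$ satisfy the hypotheses of Lemma \ref{neckform}. Let $q_j$ be the resulting value of $q$.

\medskip
\noindent\emph{Step 3: the limit of the second variation.} Fix $R$ large and $r_1$ small. Divide $\Sigma$ into the outer region $r\ge r_1$, the annuli $R\eps\le r\le r_1$, and the remaining middle parts of the necks. On the outer region, $\int M(f)$ converges to the corresponding integral of the $M(f_a)$, by Lemma \ref{shape}(a).

On a middle part, $d\theta=2\beta\,ds$. So \eqref{M} and Lemma \ref{shape}(b) give
\[
\int M(f)\longrightarrow-4\int_{|s|\le\log R}\lambda^{-4}A_{kls}F_kF_l\,ds\,d\phi,
\]
where $\lambda$ and $A$ are those of $N$.

On an annulus, $\nabla^2Y=O(\beta/r)$, and $d\theta$ differs from $\pm2\beta\,d\log r$ by a bounded form. By Lemma \ref{shape}(c), the second fundamental forms of $X$ and $Y$ differ by $O(r^{-1/2}+\eps^2r^{-3})$, and their conformal factors by $O(r^{1/2}+\eps^2r^{-2})$. Substituting into \eqref{M} and using $r\ge\eps$, we obtain
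\[
|M(f)-M_Y(f)|\le C\big(r^{-3/2}+\beta\eps^2r^{-4}\big)|\nabla f|^2\,dx\,dy .
\]
By \eqref{hardy}, the integral of the right side over the annulus is at most $C(r_1^{1/2}|\log r_1|+R^{-2})+o(1)$. Also by \eqref{hardy},
\[
\beta^2\int|\nabla f-p|^2\,d\ell\,d\phi\le C\beta .
\]
So in \eqref{Mspiral} we may replace $\nabla f$ by $p$. The conformal factor of $Y$ tends to $1$ uniformly, and we get
\[
\int M_Y(f)=-4\pi\beta^2\int|p|^2d\ell+o(1)\longrightarrow-4\pi\int_0^\delta|P^\pm|^2 .
\]

Let $t\to0$, and then let $R\to\infty$ and $r_1\to0$. We find
\begin{multline}\label{limM}
\lim\int_\Sigma M(f)=\sum_a\int_{T_a}M(f_a)\\
-\sum_j\Big(4\int_{\R\times S^1}\lambda^{-4}A_{kls}F_kF_l+4\pi\sum_\pm\int_0^\delta|P^\pm|^2\Big).
\end{multline}
In the same way, \eqref{lambda}, \eqref{bessel} and weak lower semicontinuity give
\[
\liminf\int_\Sigma(\Delta f)^2\ge\sum_a\int_{T_a}(\Delta f_a)^2+4\pi\sum_j\sum_\pm\int_0^\delta|(P^\pm)'|^2 .
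\]
Adding these,
\[
0\ge\liminf Q(f)\ge\sum_aQ_{T_a}(f_a)+\sum_jq_j .
\]

\medskip
\noindent\emph{Step 4: conclusion.} Every term on the right is nonnegative, by Lemmas \ref{torus}(a) and \ref{neckform}. So every term vanishes. Hence each $F$ is constant, each $P^\pm$ is zero, and each $f_a$ is the restriction of an element of $W$. By \eqref{match} and \eqref{jam}, the $f_a$ are the restrictions of a single $g\in W$. The orthogonality of $f$ to $W\circ X$ passes to the limit, so $g$ vanishes on an open subset of each torus. Thus all the $f_a$ vanish.

Now \eqref{limM} gives $\int_\Sigma M(f)\to0$. Since $Q(f)\le0$, it follows that $\int_\Sigma(\Delta f)^2\to0$. The other terms of \eqref{norm} tend to zero by Rellich's theorem. This contradicts \eqref{norm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Apply Propositions \ref{exist} and \ref{stable} to the configurations of Proposition \ref{config}. The first kind gives an embedded connected surface with $\chi=-4k$. It is nonorientable, since a closed orientable embedded Lagrangian surface in $\C^2$ has $\chi=0$. The second kind gives an orientable surface with $\chi=2-2k$.
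\end{proof}

\begin{rem}
The equations \eqref{e1}--\eqref{e4} can also be solved near $\sigma_j=\pi$, which gives the other Lawlor neck between the same two planes. For that neck the second fundamental form in \eqref{Ndata} changes sign, and so does the coefficient of $\kappa^2$ in Lemma \ref{neckform}. The choice $\sigma_j=0$ is therefore essential to the proof of stability. We do not claim that our surfaces minimize area globally in their Hamiltonian isotopy classes, and we have not determined the least possible $k_0$.
\end{rem}

\section{Higher dimensions and closed symplectic manifolds}

Let $L\subset\C^2$ be one of the embedded surfaces just constructed, with $t$ small. For complex valued functions on $L$ put
\[
B_\pm(f)=\int_L|\nabla f|^2\pm\operatorname{Im}\big(\bar f\,\langle\nabla\theta,\nabla f\rangle\big)\,dA .
\]
These forms are Hermitian because $\nabla\theta$ is divergence free, and $B_+(f)=B_-(\bar f)$. The formula for the mean curvature says that $\Delta z_l=i\langle\nabla\theta,\nabla z_l\rangle$. So $\mathcal H$ lies in the kernel of $B_-$.

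\begin{lem}\label{B}
For small $t$, the form $B_-$ is positive definite on $(W\otimes\C)/\mathcal H$.
\end{lem}

\begin{proof}
On a product torus, $B_-$ has eigenvalue $\sum_lm_l(m_l-1)/\rho_l^2\ge0$ on the Fourier mode $m$. So an element of $W\otimes\C$ is null on $T_a$ exactly when it lies in $\mathcal H+I(T_a)\otimes\C$. By \eqref{generic}, the sum of these forms over all the tori is positive definite on $(W\otimes\C)/\mathcal H$.

The form $B_-$ of $L$ converges to this sum as $t\to0$. Indeed, Lemma \ref{shape}(a) applies on the region $r\ge r_1$. By \eqref{lambda} and the bound $|\nabla\theta|\le C(1+\beta/r)$, the remaining region contributes $O(r_1)$.
\end{proof}

\begin{prop}\label{product}
Let $n\ge3$. For $R$ sufficiently large, $L\times S^1(R)^{n-2}\subset\C^n$ is Hamiltonian stationary and strictly stable.
\end{prop}

\begin{proof}
The phase of a product is the sum of the phases, so \eqref{HS} holds. Let $y_3,\dots,y_n$ be arclength coordinates on the circles. The form \eqref{Q} splits over the modes $f\,e^{ik\cdot y/R}$, where $k\in\mathbb Z^{n-2}$ and $f:L\to\C$. Write $s_k=\sum_lk_l$. Up to the volume of the torus, its value on such a mode is
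\begin{equation}\label{Qk}
Q_L(f)+R^{-2}B_k(f)+R^{-4}\big(|k|^4-2|k|^2+s_k^2\big)\int_L|f|^2,
\end{equation}
where
\[
B_k=(|k|^2+s_k)B_++(|k|^2-s_k)B_- .
\]
Both coefficients in $B_k$ are nonnegative. The coefficient of $R^{-4}$ is nonnegative too. It vanishes only if $k=0$, or $|k|=1$, or $|k|^2=2$ and $s_k=0$. For $k=0$ we use the strict stability of $L$.

The form $B_+-B_-$ is unchanged when a constant is added to $f$. By the Poincar\'e inequality it is bounded by $C\int|\nabla f|^2$. Since $|s_k|\le\sqrt n\,|k|$, we get $B_k\ge0$ for all large $|k|$. For these $k$, \eqref{Qk} is positive definite for every $R$.

Finitely many $k\ne0$ remain. By Lemma \ref{B}, $B_k$ is nonnegative on $W\otimes\C$. Its null space $N_k$ there is $\overline{\mathcal H}$ if $s_k=|k|^2$, is $\mathcal H$ if $s_k=-|k|^2$, and consists of the constants otherwise. In each case $N_k$ lies in the kernels of $B_k$ and $Q_L$ on all functions.

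Modulo $N_k$, write $f=f_1+f_2$, with $f_1$ in a fixed complement of $N_k$ in $W\otimes\C$, and $f_2$ orthogonal to $W\otimes\C$. Strict stability and G\aa rding's inequality give $Q_L(f)\ge c\|f_2\|^2$ in the $H^1$ norm. Also $B_k(f)\ge c\|f_1\|^2-C\|f_2\|^2$. So for large $R$, the form $Q_L+R^{-2}B_k$ is nonnegative, with null space $N_k$.

Thus \eqref{Qk} is always nonnegative. Its null vectors with $k\ne0$ are spanned by the restrictions of $z_l$, $\bar z_1z_l$, $\bar z_2z_l$ and $z_l\bar z_{l'}$, for $l,l'\ge3$, and their conjugates. These all belong to $W_n\otimes\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Theorem \ref{one} and Proposition \ref{product} give closed, connected, embedded, strictly stable examples in $\C^n$ whose first Betti numbers are unbounded. This is the first assertion.

For the second we use \cite[Theorem A]{JLS}, which states the following. Let $(Z,\omega)$ be a compact symplectic $2n$-manifold with a compatible metric, and let $L\subset\C^n$ be a compact Hamiltonian stationary Lagrangian that is rigid. Then $Z$ contains a Hamiltonian stationary Lagrangian $L'$ diffeomorphic to $L$. In normal coordinates about some point, $L'$ is a small deformation of a small dilate of $L$. If $L$ is stable, then $L'$ can be taken to be stable.

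Our examples are rigid, stable and embedded. Applying this theorem to each of them completes the proof.
\end{proof}

\begin{thebibliography}{GLO}

\bibitem[AO]{AO} A. Amarzaya and Y. Ohnita, \emph{Hamiltonian stability of certain H-minimal Lagrangian submanifolds and related problems}, S\=urikaisekikenky\=usho K\=oky\=uroku \textbf{1292} (2002), 72--93.

\bibitem[Au]{Au} M. Audin, \emph{Quelques remarques sur les surfaces lagrangiennes de Givental}, J. Geom. Phys. \textbf{7} (1990), 583--598.

\bibitem[BdC]{BdC} J. L. Barbosa and M. do Carmo, \emph{Stability of hypersurfaces with constant mean curvature}, Math. Z. \textbf{185} (1984), 339--353.

\bibitem[Bu1]{Bu1} A. Butscher, \emph{Regularizing a singular special Lagrangian variety}, arXiv:math/0110053.

\bibitem[Bu2]{Bu2} A. Butscher, \emph{Equivariant gluing constructions of contact stationary Legendrian submanifolds of the $(2n+1)$-sphere}, arXiv:math/0608275.

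\bibitem[CU]{CU} I. Castro and F. Urbano, \emph{Examples of unstable Hamiltonian-minimal Lagrangian tori in $\C^2$}, Compositio Math. \textbf{111} (1998), 1--14.

\bibitem[CW]{CW} J. Chen and M. Warren, \emph{Radial solutions of a fourth order Hamiltonian stationary equation}, arXiv:1612.02852.

\bibitem[GLO]{GLO} F. Gaia, X. Li and G. Orriols, \emph{All stable Schoen--Wolfson cones are minimizing}, arXiv:2611.27966.

\bibitem[Gi]{Gi} A. B. Givental, \emph{Lagrangian imbeddings of surfaces and unfolded Whitney umbrella}, Funct. Anal. Appl. \textbf{20} (1986), 197--203.

\bibitem[HR1]{HR1} F. H\'elein and P. Romon, \emph{Hamiltonian stationary Lagrangian surfaces in $\C^2$}, Comm. Anal. Geom. \textbf{10} (2002), 79--126.

\bibitem[HR2]{HR2} F. H\'elein and P. Romon, \emph{Weierstrass representation of Lagrangian surfaces in four-dimensional space using spinors and quaternions}, Comment. Math. Helv. \textbf{75} (2000), 668--680.

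\bibitem[Jo]{Jo} D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications}, J. Differential Geom. \textbf{63} (2003), 279--347.

\bibitem[JLS]{JLS} D. Joyce, Y.-I. Lee and R. Schoen, \emph{On the existence of Hamiltonian stationary Lagrangian submanifolds in symplectic manifolds}, Amer. J. Math. \textbf{133} (2011), 1067--1092.

\bibitem[Ka]{Ka} N. Kapouleas, \emph{Compact constant mean curvature surfaces in Euclidean three-space}, J. Differential Geom. \textbf{33} (1991), 683--715.

\bibitem[La]{La} G. Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989), 437--446.

\bibitem[LL]{LL} T.-K. Lee and Y.-I. Lee, \emph{Stability of Lagrangian shrinking surfaces}, arXiv:2612.09721.

\bibitem[Ne]{Ne} S. Nemirovski, \emph{Homology class of a Lagrangian Klein bottle}, Izv. Math. \textbf{73} (2009), 689--698.

\bibitem[Oh]{Oh} Y.-G. Oh, \emph{Volume minimization of Lagrangian submanifolds under Hamiltonian deformations}, Math. Z. \textbf{212} (1993), 175--192.

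\bibitem[RW]{RW} B. Roth and W. Whiteley, \emph{Tensegrity frameworks}, Trans. Amer. Math. Soc. \textbf{265} (1981), 419--446.

\bibitem[SW]{SW} R. Schoen and J. Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. \textbf{58} (2001), 1--86.

\bibitem[Sh]{Sh} V. Shevchishin, \emph{Lagrangian embeddings of the Klein bottle and combinatorial properties of mapping class groups}, Izv. Math. \textbf{73} (2009), 797--859.

\end{thebibliography}

\end{document}
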